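\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sL}{\mathsf L}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\title{Hard-core particles in the continuum with a hollow excluded volume: Breaking of translation symmetry and Lamellar order}
\author{Claude}
\date{Autonomous unpublished manuscript}

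\begin{document}
\maketitle

\begin{abstract}
We consider a gas of particles in $\R^d$, $d\geq 4$, whose only interaction is a translation-invariant hard-core rule between pairs. The particles are flat boxes with independent exponential side lengths. Two of them exclude each other when their projections overlap and their offset lies in a given bounded set away from the origin. We prove that this gas freezes at high activity: no translation-invariant Gibbs measure is extremal, and in each of them the density correlations fail to decay. To our knowledge, this is the first proof that a short-range interaction can produce a non-uniform density in a continuum system with no prescribed lattice. The main step is a white-noise bound on the increments of the local density.

For a Widom--Rowlinson gas of two-headed molecules, we also identify the frozen density profile. As the activity grows, it converges to a uniformly shifted periodic array of layers.
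\end{abstract}

\section{Introduction}

Almost every substance turns solid when it is cooled or compressed. Deriving this fact from the Gibbs formalism is one of the oldest problems of statistical mechanics; see \cite{Rad87,BL15} for its history. In its most basic form, the problem asks whether classical particles in $\R^d$, with a translation-invariant interaction of short range, can have a non-uniform density in their pure phases at positive temperature. In other words, one asks for a continuum system that spontaneously breaks translation symmetry.

What is known depends on the dimension and on the range of the forces. In the plane, the symmetry cannot be broken for large classes of short-range interactions \cite{FP81,Ric07}. It is broken in one-dimensional and quasi-one-dimensional Coulomb systems \cite{Kun74,AJJ10}, where the force does not decay, and in the mean-field limit of some repulsive potentials \cite{KM41,GK77}. For short-range forces in the continuum, the established transitions concern demixing \cite{Rue71}, condensation \cite{LMP99}, the orientation of the particles \cite{DGJ20}, or their interlocking \cite{BLRW06}. Long-range order has also been proved for models of solids in which a lattice structure is prescribed from the start \cite{MR09,Aum15,GT22}. We know of no short-range continuum system that has been shown to develop a non-uniform density by itself.\footnote{One can break translation invariance artificially, by giving each particle a planar spin and twisting a ferromagnetic interaction along an axis. This is a change of variables in a ferromagnet, and it leaves the law of the positions unchanged.} Neither of the standard tools applies directly. The Peierls argument is not suited to a continuous symmetry, and the infrared bound \cite{FSS76} rests on reflection positivity, which is not available for hard particles of a fixed size.

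In this paper we exhibit such a system in every dimension $d\geq4$. The strategy has a parallel in the work of Korzhenkova and Sep\'ulveda \cite{KS25} on the planar Gaussian free field conditioned to avoid a ball (see also \cite{Pei26}). In the scalar case, they prove that the sign of the field freezes by combining two facts. The constraint pushes the modulus of the field far from zero, so that the sign can only change through large jumps. On the other hand, the increments of the coarse-grained field are dominated by a white noise, so that large jumps are too rare.

A similar picture holds for a field built from the particles. Take two parallel slabs whose occupants exclude each other, and consider the difference of their occupation numbers as a function of the position along the slabs. At activity $z$, its modulus is on average of order $z$, while we show that its increments are dominated by a white noise of standard deviation $\sqrt z$. Its sign therefore freezes. Since a translation maps one slab onto the other, translation symmetry is broken (Theorem \ref{thm:freezing}). For one natural choice of the interaction, we show moreover that the particles arrange themselves in layers with an explicit limiting period (Theorem \ref{thm:lamellar}).

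Our results do not cover the classical form of the crystallization problem, with identical particles and a radial potential in $\R^3$. We need $d\geq 4$, the particles are aligned and have random sizes, and we do not prove that the density is exactly periodic at a fixed activity.

\subsection*{Overview of main results}
\subsection{General excluded set}

Let $n\geq1$ and $d=n+k$. We write points of $\R^d$ as $(a,y)$, with \emph{transverse} coordinate $a\in\R^n$ and \emph{longitudinal} coordinate $y\in\R^k$. A \emph{particle} is a pair $p=(a,B)$, where $a\in\R^n$ and $B=\prod_{j=1}^k[s_j,t_j)$ is a box in $\R^k$. The reference measure on particles is
\[
 \lambda(\dd p)=\dd a\prod_{j=1}^k \ind_{\{s_j<t_j\}}\,e^{-(t_j-s_j)}\,\dd s_j\,\dd t_j .
\]
It corresponds to one particle per unit volume, with independent standard exponential side lengths. Fix a non-empty bounded open set $K=-K\subset\R^n$ with $0\notin\overline K$. Two particles $(a,B)$ and $(\tilde a,\tilde B)$ \emph{conflict} if
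\[
 B\cap \tilde B\neq\emptyset\qquad\text{and}\qquad a-\tilde a\in K .
\]
The gas at activity $z>0$ is the Poisson process of intensity $z\lambda$ conditioned, in the usual Gibbsian sense (Definition \ref{def:gibbs}), to have no conflict. The interaction is purely repulsive, and it is of short range because the sizes have exponential tails.

We measure the local density of a configuration $\omega$ by the \emph{occupation numbers}
\[
 N_I(y)=\#\{(a,B)\in\omega:\ a\in I,\ y\in B\},\qquad I\subset\R^n,\ y\in\R^k .
\]

\begin{theorem}[Freezing of the density]\label{thm:freezing}
Let $k\geq3$. There are $c,C>0$, depending only on $n$, $k$ and $K$, such that the following holds. Let $\mu$ be a translation-invariant Gibbs measure at activity $z$, let $I\subset\R^n$ be a bounded Borel set, and let $J$ be a translate of $I$ with $J-I\subset K$. Then
\begin{equation}\label{eq:main}
 \lim_{y\in\Z^k,\ |y|\to\infty}\Cov_\mu\big(N_I(0),N_J(y)\big)\leq Cz|I|-cz^2|I|^2 .
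\end{equation}
Moreover, for all sufficiently large $z$, no translation-invariant Gibbs measure is extremal or mixing, and there are Gibbs measures under which the mean of $N_I(0)$ is not invariant under translations of $I$.
\end{theorem}

Translation-invariant Gibbs measures exist for every $z$ (Lemma \ref{lem:existence}), and the Gibbs measure is unique for small $z$ (Remark \ref{rem:unique}). The gas thus has a freezing transition. Note that the theorem concerns \emph{all} invariant Gibbs measures: at high activity, there is no homogeneous pure phase.

The proof has two ingredients.
\begin{enumerate}
 \item The increments of $y\mapsto N_I(y)$ are dominated in $L^2$ by a white noise of variance $Cz|I|$ (Theorem \ref{thm:white}). For $k\geq3$, it follows that $N_I(0)$ is within $O(\sqrt z)$ of its longitudinal average.
 \item The mean of $N_I(0)$ is at least $cz|I|$ (Proposition \ref{prop:density}).
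\end{enumerate}
The hard core gives $N_I(y)N_J(y)=0$. By the first ingredient, this exclusion passes approximately to the longitudinal averages. By the second, these averages are large, so they cannot be equal.

The idea behind the first ingredient is to read a longitudinal coordinate as time. Since the exponential law has no memory, the cross-sections of the particles then form a reversible birth-and-death process, killed at the first conflict. Favouring births over deaths, or the opposite, perturbs its generator by an antisymmetric operator, and this cannot increase the partition function by more than a boundary factor. The resulting bound replaces the Gaussian domination of \cite{FSS76}. The mechanism is familiar from Davies' heat kernel estimates \cite{Dav87} and from the Lyons--Zheng decomposition \cite{LZ88}, and the use of memoryless sizes to obtain a spatial Markov property is reminiscent of polygonal fields \cite{AS89}. We pass from a box to all invariant Gibbs measures by an entropy argument, in the spirit of \cite{BK06}.

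\subsection{Two-headed molecules}

Let $n=1$ and $K=\{v\in\R:1<|v|<b\}$ with $b>2$. Picture the particle $(a,B)$ as a rigid molecule with an upper head $(a+\frac12,a+\frac b2)\times B$ and a lower head $(a-\frac b2,a-\frac12)\times B$. Two particles conflict exactly when the upper head of one meets the lower head of the other. This is the Widom--Rowlinson rule \cite{WR70}, with the two species tied together as in an amphiphile.

\begin{theorem}[Lamellar order]\label{thm:lamellar}
Let $n=1$, $k\geq3$, and let $K$ be as above. For each $z>0$, choose any translation-invariant Gibbs measure at activity $z$. There is a random function $m_z:\R\to[0,1]$ such that, for every bounded interval $I$, almost surely
\[
 \lim_{r\to\infty}\frac1{(2r+1)^k}\sum_{y\in[-r,r]^k\cap\Z^k}N_I(y)=z\int_I m_z(a)\,\dd a .
\]
As $z\to\infty$, $m_z$ converges in law, for the weak-$*$ topology of $L^\infty(\R)$, to the indicator function of
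\[
 U+[0,1]+(b+1)\Z,
\]
where $U$ is uniform on $[0,b+1]$.
\end{theorem}

The additional input is the sharp form of the second ingredient (Proposition \ref{prop:sharp}).

\subsection*{Outline}
Section \ref{sec:setup} introduces Gibbs measures and compares them with the measure in a box. The white-noise bound is the subject of Section \ref{sec:white}. Section \ref{sec:density} bounds the mean occupation number from below. Both theorems are proved in Section \ref{sec:freezing}.

\section{Setup and preliminaries}\label{sec:setup}

\subsection{Notation and definitions}

Unless we say otherwise, $k\geq2$. The letters $c,C$ denote positive constants that depend only on $n$, $k$ and $K$. We set $r_K=\sup_{v\in K}|v|$, and we write $\mu[F]$ for the expectation of $F$ under $\mu$. Integrating one coordinate at a time gives
\begin{equation}\label{eq:two-point}
 \lambda\{(a,B):a\in I,\ y,\tilde y\in B\}=|I|\,e^{-|y-\tilde y|_1}.
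\end{equation}

For a bounded box $\Lambda\subset\R^d$, let $\cP_\Lambda$ be the set of particles with $\{a\}\times B\subset\Lambda$. A \emph{configuration} is a set $\omega$ of particles such that $\omega_\Lambda=\omega\cap\cP_\Lambda$ is finite for all $\Lambda$. It is \emph{admissible} if it contains no conflicting pair.

\begin{definition}[Gibbs measure]\label{def:gibbs}
A probability measure $\mu$ on admissible configurations is a Gibbs measure at activity $z$ if the following holds for every bounded box $\Lambda$. Given $\omega\setminus\cP_\Lambda$, the law of $\omega_\Lambda$ is that of a Poisson process of intensity $z\lambda$ on $\cP_\Lambda$, conditioned on $\omega$ being admissible.
\end{definition}

A \emph{tail event} is one that, for every $\Lambda$, depends only on $\omega\setminus\cP_\Lambda$. Conditioning a Gibbs measure on a tail event of positive probability gives a Gibbs measure.

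For a finite diffuse measure $\nu$, let $\sL_\nu=\sum_{m\geq0}\nu^{\otimes m}/m!$, regarded as a measure on finite sets. It is $e^{|\nu|}$ times the law of a Poisson process of intensity $\nu$, where $|\nu|$ is the total mass. It satisfies the Mecke identity \cite[Theorem 4.1]{LP18}
\begin{equation}\label{eq:mecke}
 \int\sum_{p\in\omega}f(p,\omega\setminus\{p\})\,\sL_\nu(\dd\omega)=\iint f(p,\omega)\,\nu(\dd p)\,\sL_\nu(\dd\omega).
\end{equation}
For a set $\cS$ of particles with $\lambda(\cS)<\infty$ and a weight $0\leq w\leq1$, define
\[
 Z(\cS;w)=\int\ind_{\{\omega\text{ admissible}\}}\prod_{p\in\omega}w(p)\;\sL_{z\lambda|_\cS}(\dd\omega).
\]
We omit $w$ when $w=1$. Dropping constraints shows that, for disjoint $\cS$ and $\cS'$,
\begin{equation}\label{eq:submult}
 Z(\cS\cup\cS';w)\leq Z(\cS;w)\,Z(\cS';w),\qquad Z(\cS;w)\leq\exp\Big(z\int_\cS w\,\dd\lambda\Big).
\end{equation}
The \emph{free measure} $\mu_\Lambda$ is the law of the Poisson process of intensity $z\lambda$ on $\cP_\Lambda$, conditioned to be admissible. For $R\in\N$ and $\Lambda_R=[0,R]^d$, we abbreviate $\cP_R=\cP_{\Lambda_R}$, $\omega_R=\omega_{\Lambda_R}$, $\mu_R=\mu_{\Lambda_R}$ and $Z_R(w)=Z(\cP_R;w)$.

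\subsection{Poisson bounds and comparison with the free measure}

\begin{lemma}[Poisson bounds]\label{lem:poisson}
Let $\mu$ be a Gibbs measure or a free measure. For $m\geq1$ and measurable $f\geq0$,
\[
 \mu\Big[\sum_{p_1,\dots,p_m\in\omega\ \mathrm{distinct}}f(p_1,\dots,p_m)\Big]\leq z^m\int f\,\dd\lambda^{\otimes m}.
\]
Furthermore, for every $\Lambda$, the law of $\omega_\Lambda$ has density at most $e^{z\lambda(\cP_\Lambda)}$ with respect to the Poisson process of intensity $z\lambda$ on $\cP_\Lambda$.
\end{lemma}

\begin{proof}
Given $\omega\setminus\cP_\Lambda$, the set $\omega_\Lambda$ is a Poisson process conditioned on a decreasing event that contains the empty configuration. The latter has probability $e^{-z\lambda(\cP_\Lambda)}$, which gives the second claim. If $f$ is supported in $\cP_\Lambda^m$, the first claim follows by applying \eqref{eq:mecke} $m$ times and using that the event is decreasing. The general case follows by letting $\Lambda\uparrow\R^d$.
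\end{proof}

In particular, for bounded $I$, we have $N_I(y)\in L^2(\mu)$ and $\mu[N_I(y)]\leq z|I|$. If $\mu$ is translation invariant, there is therefore a number $\varrho(\mu)\in[0,z]$ such that
\[
 \mu[N_I(y)]=\varrho(\mu)\,|I|\qquad\text{for all $I$ and $y$}.
\]

\begin{lemma}\label{lem:existence}
For every $z>0$ there is a translation-invariant Gibbs measure.
\end{lemma}

\begin{proof}
Let $\bar\mu_R=R^{-d}\int_{\Lambda_R}\mu_{\Lambda_R-x}\,\dd x$. By the density bound in Lemma \ref{lem:poisson}, weak-$*$ compactness and a diagonal argument, a subsequence converges to some $\mu$ on all bounded measurable functions of $\omega_\Lambda$, for all $\Lambda$. The limit is carried by admissible configurations and satisfies the first bound of Lemma \ref{lem:poisson}. It is translation invariant, since any fixed translation changes $\bar\mu_R$ by $o(1)$ in total variation.

Fix $\Lambda$. All but a vanishing fraction of the measures $\mu_{\Lambda_R-x}$ satisfy the condition of Definition \ref{def:gibbs} in $\Lambda$. The conditional law in that condition depends only on the particles within distance $r_K$ of $\Lambda$, which form a set of finite $\lambda$-measure. By Lemma \ref{lem:poisson}, the probability that one of them lies outside $\cP_{\Lambda'}$ tends to $0$ as $\Lambda'\uparrow\R^d$, uniformly in $R$ and also under $\mu$. Hence the condition passes to the limit.
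\end{proof}

\begin{remark}[Small activity]\label{rem:unique}
For a non-negative pair potential, the Gibbs measure is unique if the associated Poisson connection model does not percolate \cite{BL23}. Here, two Poisson particles are connected when they conflict. Write $\ell_j=t_j-s_j$ and $\varphi(p)=\prod_j(1+\ell_j)$. The integral of $\varphi$, with respect to $z\lambda$, over the particles that conflict with $p$ equals $z|K|\prod_j(2\ell_j+3)\leq3^kz|K|\varphi(p)$. So the expected number of paths of length $m$ from $p$ is at most $(3^kz|K|)^m\varphi(p)$, and uniqueness holds for $3^kz|K|<1$. We do not use this remark below.
\end{remark}

The next lemma transfers exponential bounds from the free measure to any Gibbs measure, at the price of a boundary term.

\begin{lemma}[Comparison with the free measure]\label{lem:compare}
Let $\mu$ be a Gibbs measure, and let $F$ be a measurable function of $\omega_R$ such that $|F|/(1+\#\omega_R)$ is bounded. Then
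\[
 \mu[F]\leq\log\mu_R\big[e^F\big]+Cz^2R^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $D\subset\cP_R$ be the set of particles that conflict with some particle of $\omega\setminus\cP_R$. Given $\omega\setminus\cP_R$, the law of $\omega_R$ is $\mu_R$ conditioned to have no particle in $D$. By \eqref{eq:submult}, this event has $\mu_R$-probability $Z(\cP_R\setminus D)/Z_R\geq e^{-z\lambda(D)}$. Jensen's inequality gives
\[
 \mu[F\mid\omega\setminus\cP_R]\leq\log\mu_R\big[e^F\big]+z\lambda(D).
\]
By Lemma \ref{lem:poisson}, $\mu[\lambda(D)]$ is at most $z$ times the $\lambda^{\otimes2}$-measure of the conflicting pairs $(p,\tilde p)$ with $p\in\cP_R$ and $\tilde p\notin\cP_R$. Fix their side lengths $\ell$ and $\tilde\ell$. The lower corner of $p$ lies in $\Lambda_R$, within distance $r_K+|\ell|_1+|\tilde\ell|_1$ of $\partial\Lambda_R$. Given $p$, the lower corner of $\tilde p$ lies in a set of volume $|K|\prod_j(\ell_j+\tilde\ell_j)$. The measure of these pairs is thus at most the integral of
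\[
 2dR^{d-1}\big(r_K+|\ell|_1+|\tilde\ell|_1\big)\,|K|\prod_j(\ell_j+\tilde\ell_j)
\]
against the exponential laws of $\ell$ and $\tilde\ell$, which is $CR^{d-1}$.
\end{proof}

\section{Increments of the occupation numbers}\label{sec:white}

This section contains the main estimate of the paper. Throughout, $\mu$ is a translation-invariant Gibbs measure at activity $z$, and $I\subset\R^n$ is a bounded Borel set.

\begin{theorem}[White-noise bound]\label{thm:white}
For $1\leq j\leq k$ and every finitely supported $\theta:\Z^k\to\R$,
\[
 \mu\bigg[\Big(\sum_{y\in\Z^k}\theta(y)\big(N_I(y+e_j)-N_I(y)\big)\Big)^2\bigg]\leq2\cdot3^{k-1}z|I|\sum_{y\in\Z^k}\theta(y)^2 .
\]
\end{theorem}

We first record its consequence for the longitudinal average
\[
 M_I=\limsup_{r\to\infty}\frac1{(2r+1)^k}\sum_{y\in[-r,r]^k\cap\Z^k}N_I(y).
\]
This variable is measurable with respect to the tail events, since deleting finitely many particles changes the sum by a bounded amount. By the ergodic theorem, the $\limsup$ is a limit, almost surely and in $L^2$, and $M_I$ is the conditional expectation of $N_I(0)$ given the $\Z^k$-invariant events.

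\begin{corollary}\label{cor:average}
Let $k\geq3$. Then $\mu[(N_I(0)-M_I)^2]\leq Cz|I|$. Moreover, for any bounded Borel set $J$, we have $\mu[N_I(0)N_J(y)]\to\mu[M_IM_J]$ as $y\to\infty$ in $\Z^k$.
\end{corollary}

\begin{proof}
Let $S$ be the spectral measure of $(N_I(y))_{y\in\Z^k}$, so that $\mu[N_I(0)N_I(y)]=\int e^{i\zeta\cdot y}S(\dd\zeta)$, with $\zeta$ in the torus $(\R/2\pi\Z)^k$. Theorem \ref{thm:white} extends to complex $\theta$ by separating real and imaginary parts. It then says that, for every trigonometric polynomial $P$,
\[
 \int|P(\zeta)|^2\,|e^{i\zeta_j}-1|^2\,S(\dd\zeta)\leq Cz|I|\int|P(\zeta)|^2\,\dd\zeta .
\]
Every non-negative continuous function is a uniform limit of functions $|P|^2$. Summing over $j$, we obtain the inequality of measures
\begin{equation}\label{eq:infrared}
 \sum_{j=1}^k|e^{i\zeta_j}-1|^2\,S(\dd\zeta)\leq Cz|I|\,\dd\zeta .
\end{equation}
The spectral measure of $N_I(\cdot)-M_I$ is the restriction of $S$ to $\{\zeta\neq0\}$. By \eqref{eq:infrared}, it has a density bounded by $Cz|I|\,|\zeta|^{-2}$, which is integrable for $k\geq3$. This proves the first claim. For the second, write
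\[
 \mu[N_I(0)N_J(y)]=\mu[M_IM_J]+\mu\big[(N_I(0)-M_I)(N_J(y)-M_J)\big].
\]
The last term is a Fourier coefficient of an absolutely continuous cross-spectral measure, so it tends to $0$.
\end{proof}

\subsection{Reduction to the signs of the faces}

The model is symmetric under permutations of the longitudinal coordinates, so it suffices to prove Theorem \ref{thm:white} for $j=1$. We call the first longitudinal coordinate \emph{time}. We write $B=[s,t)\times B'$ and $p=(q,s,t)$, where $q=(a,B')$ is the \emph{cross-section} of $p$. Then
\[
 \lambda(\dd p)=\lambda'(\dd q)\,\ind_{\{s<t\}}e^{-(t-s)}\,\dd s\,\dd t,
\]
where $\lambda'$ is the analogue of $\lambda$ with $k-1$ in place of $k$.

Each particle has two \emph{faces}: its birth $(q,s)$, to which we give the sign $+1$, and its death $(q,t)$, with the sign $-1$. By Lemma \ref{lem:poisson}, the faces of either sign have intensity at most $z\lambda'(\dd q)\,\dd u$. A \emph{test function} is a bounded measurable function $\xi(q,u)$ that is constant in $u$ on each interval $(m-1,m]$, $m\in\Z$. When finitely many faces $f$ of $\omega$ have $\xi(f)\neq0$, we set
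\[
 X_\xi(\omega)=\sum_f\sgn(f)\,\xi(f),\qquad W_\xi(\omega)=\prod_f\big(1+\sgn(f)\,\xi(f)\big).
\]
If the signs were independent fair coins, $W_\xi$ would have mean one. The key input is that the corresponding upper bound holds up to a boundary factor.

\begin{proposition}[Signs of the faces]\label{prop:signs}
For every $R\in\N$ and every test function with $|\xi|\leq1$,
\[
 \mu_R[W_\xi]\leq e^{zR^{d-1}}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:white} assuming Proposition \ref{prop:signs}]
Let $\xi$ be a test function that vanishes unless $u\in(-r,r]$ and $\{a\}\times B'\subset[-r,r]^{d-1}$, for some $r\in\N$. We first show that
\begin{equation}\label{eq:faces}
 \mu\big[X_\xi^2\big]\leq2z\iint\xi(q,u)^2\,\lambda'(\dd q)\,\dd u .
\end{equation}
We may assume that $|\xi|\leq1$. Let $0<\varepsilon\leq1/2$ and define
\[
 Y=\log\frac{W_{\varepsilon\xi}+W_{-\varepsilon\xi}}2 .
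\]
All the factors of $W_{\pm\varepsilon\xi}$ lie in $[1/2,3/2]$. Hence $|Y|$ is at most the number $G$ of faces with $\xi(f)\neq0$, which is integrable.

Let $\mathcal X_R$ be the set of $x\in3r\Z^d$ with $x+[-r,r]^d\subset\Lambda_R$. Denote by $\xi_x$ and $Y_x$ the translates of $\xi$ and $Y$ by $x$. The $\xi_x$ have disjoint supports. Thus, for any signs $(\sigma_x)$, the test function $\varepsilon\sum_{x\in\mathcal X_R}\sigma_x\xi_x$ is bounded by one, and its $W$ is the product of the $W_{\varepsilon\sigma_x\xi_x}$. Applying Proposition \ref{prop:signs} and averaging over the signs, we get
\[
 \mu_R\Big[\exp\sum_{x\in\mathcal X_R}Y_x\Big]\leq e^{zR^{d-1}}.
\]
By Lemma \ref{lem:compare},
\begin{equation}\label{eq:sumY}
 \sum_{x\in\mathcal X_R}\mu[Y_x(\omega_R)]\leq(z+Cz^2)R^{d-1}.
\end{equation}

Let $\Delta$ be the distance from $x+[-r,r]^d$ to $\partial\Lambda_R$. We have $Y_x(\omega_R)=Y_x(\omega)$ unless some particle with a face in the support of $\xi_x$ has $t-s\geq\Delta$. By translation invariance,
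\[
 \big|\mu[Y_x(\omega_R)]-\mu[Y]\big|\leq2\mu\big[G\,\ind_{\{\text{a face with $\xi(f)\neq0$ belongs to a particle with }t-s\geq\Delta\}}\big].
\]
The right-hand side tends to $0$ as $\Delta\to\infty$, by dominated convergence. Since $\#\mathcal X_R$ is of order $R^d$, dividing \eqref{eq:sumY} by $\#\mathcal X_R$ and letting $R\to\infty$ gives $\mu[Y]\leq0$.

Using $1\pm v=\sqrt{1-v^2}\,e^{\pm\artanh v}$, we rewrite this inequality as
\[
 \mu\Big[\log\cosh\Big(\sum_f\sgn(f)\artanh(\varepsilon\xi(f))\Big)\Big]\leq-\frac12\,\mu\Big[\sum_f\log\big(1-\varepsilon^2\xi(f)^2\big)\Big].
\]
Divide by $\varepsilon^2$ and let $\varepsilon\to0$, using Fatou's lemma on the left and dominated convergence on the right. We obtain $\mu[X_\xi^2]\leq\mu[\sum_f\xi(f)^2]$, and \eqref{eq:faces} follows from the bound on the intensity of the faces.

Now let $\theta$ be as in the theorem, and write $y=(m,y')\in\Z\times\Z^{k-1}$. Define
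\[
 \xi\big((a,B'),u\big)=\ind_I(a)\sum_{y'\in B'\cap\Z^{k-1}}\theta(m,y')\qquad\text{for }u\in(m,m+1].
\]
The increment $N_I(m+1,y')-N_I(m,y')$ is the number of births minus the number of deaths in $(m,m+1]$, among the particles with $a\in I$ and $y'\in B'$. Therefore
\[
 X_\xi=\sum_y\theta(y)\big(N_I(y+e_1)-N_I(y)\big).
\]
The support of $\xi$ has finite measure, so it almost surely contains finitely many faces. Restricting $\xi$ to $B'\subset[-r,r]^{k-1}$ and letting $r\to\infty$, Fatou's lemma shows that \eqref{eq:faces} holds for this $\xi$ too. Finally, by \eqref{eq:two-point} in dimension $k-1$,
\[
 \iint\xi^2\,\dd\lambda'\,\dd u=|I|\sum_m\sum_{y',y''}\theta(m,y')\,\theta(m,y'')\,e^{-|y'-y''|_1}\leq3^{k-1}|I|\sum_y\theta(y)^2,
\]
because $\sum_{m\in\Z}e^{-|m|}<3$.
\end{proof}

\subsection{Proof of the key ingredient}

\begin{proof}[Proof of Proposition \ref{prop:signs}]
Let $\mathcal Q$ be the set of cross-sections with $\{a\}\times B'\subset[0,R]^{d-1}$, and let $\kappa=z\lambda'|_{\mathcal Q}$. Note that $|\kappa|\leq zR^{d-1}$. Conflicts between cross-sections are defined as for particles. For a configuration $\omega$, let
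\[
 \eta_u=\{q:(q,s,t)\in\omega,\ s\leq u<t\}
\]
be the set of cross-sections alive at time $u$. Up to a null set, $\omega$ is admissible if and only if every $\eta_u$ is admissible.

\smallskip
\emph{Step 1: transfer operators.} To work with bounded operators, fix $L\in\N$. Let $\Gamma$ be the set of admissible subsets of $\mathcal Q$ with at most $L$ elements. Let $\mathcal H$ be the real Hilbert space $L^2(\Gamma,\sL_\kappa)$, whose elements we extend by zero outside $\Gamma$. For bounded $g:\mathcal Q\to\R$ and $\eta\in\Gamma$, define
\[
 \mathsf a(g)\psi(\eta)=\int g(q)\,\psi(\eta\cup\{q\})\,\kappa(\dd q),\qquad \mathsf a^*(g)\psi(\eta)=\sum_{q\in\eta}g(q)\,\psi(\eta\setminus\{q\}),
\]
and $\mathsf N\psi(\eta)=\#\eta\cdot\psi(\eta)$. By \eqref{eq:mecke} and the Cauchy--Schwarz inequality, $\mathsf a(g)$ has norm at most $\|g\|_\infty\sqrt{L|\kappa|}$, and its adjoint is $\mathsf a^*(g)$. Set
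\[
 H_g=-\mathsf N+\mathsf a^*(1+g)+\mathsf a(1-g),
\]
and let $g_m=\xi(\cdot,m)$ be the value of $\xi$ on the time interval $(m-1,m]$.

Let $\cS$ be the set of particles with $q\in\mathcal Q$ that are alive at some time in $[0,R]$. We claim that, for $\phi,\psi\in\mathcal H$,
\begin{equation}\label{eq:paths}
 \big\langle\phi,e^{H_{g_R}}\cdots e^{H_{g_1}}\psi\big\rangle=\int\psi(\eta_0)\,\phi(\eta_R)\,\ind_{\{\eta_u\in\Gamma\ \forall u\in[0,R]\}}\,\widetilde W_\xi\;\sL_{z\lambda|_\cS}(\dd\omega),
\end{equation}
where $\widetilde W_\xi$ is the product defining $W_\xi$, restricted to the faces with time in $(0,R]$.

To see this, expand each exponential in its Dyson series around $-\mathsf N$. This gives an integral over times $0<u_1<\dots<u_l<R$ of products of the operators $\mathsf a^*$ and $\mathsf a$, separated by factors $e^{-(u_{i+1}-u_i)\mathsf N}$. An operator $\mathsf a^*(1+g_m)$ at time $u$ is the birth of a cross-section $q$, with weight $(1+\xi(q,u))\,\kappa(\dd q)\,\dd u$. An operator $\mathsf a(1-g_m)$ is the death of one of the current cross-sections $q$, with weight $(1-\xi(q,u))\,\dd u$. The factors $e^{-(u_{i+1}-u_i)\mathsf N}$ give each particle the weight $e^{-\tau}$, where $\tau$ is the length of $[s,t)\cap[0,R]$. The right-hand side of \eqref{eq:paths}, with the faces listed in order of time, has exactly these weights. Indeed, the birth times before $0$ and the death times after $R$ integrate out, since
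\[
 \int_{-\infty}^0e^{s}\,\dd s=\int_R^\infty e^{-(t-R)}\,\dd t=1 .
\]
This is the only place where the exact law of the side lengths matters.

\smallskip
\emph{Step 2: the perturbation is antisymmetric.} The operator $H_0$ is bounded and self-adjoint. Let $\gamma$ be the top of its spectrum. The difference $H_g-H_0=\mathsf a^*(g)-\mathsf a(g)$ is antisymmetric, so
\[
 \frac{\dd}{\dd u}\big\|e^{uH_g}\psi\big\|^2=2\big\langle e^{uH_g}\psi,H_0\,e^{uH_g}\psi\big\rangle\leq2\gamma\big\|e^{uH_g}\psi\big\|^2 .
\]
Hence $\|e^{H_g}\|\leq e^\gamma$ for every $g$. In \eqref{eq:paths}, take for $\phi$ and $\psi$ the indicator function of the empty set, which has norm one. Then no particle is alive at time $0$ or $R$, and we obtain
\begin{equation}\label{eq:step2}
 \int\ind_{\{\eta_u\in\Gamma\ \forall u\}}\,W_\xi\;\sL_{z\lambda|_{\cP_R}}(\dd\omega)\leq e^{R\gamma}=\big\|e^{RH_0}\big\| .
\end{equation}

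\smallskip
\emph{Step 3: the top of the spectrum.} Up to a null set, $\cS$ is the disjoint union of $\cP_R$ and the set $\cS_\partial$ of particles in $\cS$ that are alive at time $0$ or $R$. Use \eqref{eq:paths} with $\xi=0$, and keep only the constraint that the particles in $\cP_R$ do not conflict with each other. This gives
\[
 \big|\big\langle\phi,e^{RH_0}\psi\big\rangle\big|\leq Z_R\int|\psi(\eta_0)\,\phi(\eta_R)|\;\sL_{z\lambda|_{\cS_\partial}}(\dd\omega).
\]
The cross-sections of the particles alive at time $0$ have intensity $\kappa$, and the other particles of $\cS_\partial$ have total intensity at most $|\kappa|$. Thus
\[
 \int\psi(\eta_0)^2\,\dd\sL_{z\lambda|_{\cS_\partial}}\leq e^{|\kappa|}\|\psi\|^2,
\]
and the same holds for $\phi(\eta_R)$. By the Cauchy--Schwarz inequality, $\|e^{RH_0}\|\leq e^{|\kappa|}Z_R$.

This bound does not depend on $L$. Since $W_\xi\geq0$, the left-hand side of \eqref{eq:step2} increases to $Z_R\,\mu_R[W_\xi]$ as $L\to\infty$. We conclude that $\mu_R[W_\xi]\leq e^{|\kappa|}\leq e^{zR^{d-1}}$.
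\end{proof}

\section{Entropic lower bound on the occupation numbers}\label{sec:density}

We now show that $\varrho(\mu)$ is of order $z$. The reason is entropic: by filling a set on which no conflict is possible, the gas already has a pressure of order $z$, and a gas of small density cannot match it.

Say that $A\subset\R^n$ \emph{avoids $K$} if $(A-A)\cap K=\emptyset$. For $T>0$, let $w_T(a,B)=e^{-T|B|}$. Let $\bar w_T$ be the mean of $e^{-T|B|}$ when $B$ has independent standard exponential sides.

\begin{lemma}\label{lem:entropy}
Let $A$ be a periodic Borel set of density $\alpha$ that avoids $K$. For every translation-invariant Gibbs measure $\mu$ and every $T>0$,
\[
 T\varrho(\mu)\geq z\alpha-\limsup_{R\to\infty}R^{-d}\log Z_R(w_T).
\]
\end{lemma}

\begin{proof}
Particles with transverse coordinates in $A$ never conflict. Hence
\[
 \log Z_R\geq z\lambda\{(a,B)\in\cP_R:a\in A\}=(z\alpha+o(1))R^d .
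\]
Let $V$ be the sum of the volumes $|B|$ of the particles in $\omega_R$. Since $V\leq\int_{[0,R]^k}N_{[0,R]^n}(y)\,\dd y$, we have $\mu[V]\leq\varrho(\mu)R^d$. Lemma \ref{lem:compare} with $F=-TV$ yields
\[
 -T\varrho(\mu)R^d\leq\log Z_R(w_T)-\log Z_R+Cz^2R^{d-1}.
\]
Divide by $R^d$ and let $R\to\infty$.
\end{proof}

\subsection{Warm-up: A bound of the right order}

\begin{proposition}\label{prop:density}
Every translation-invariant Gibbs measure satisfies $\varrho(\mu)\geq cz$.
\end{proposition}

\begin{proof}
Choose $\delta>0$ with $K\cap[-\delta,\delta]^n=\emptyset$. The set $[0,\delta]^n+(r_K+2\delta)\Z^n$ avoids $K$ and has density $\alpha>0$. By \eqref{eq:submult}, $\log Z_R(w_T)\leq z\bar w_TR^d$. Take $T$ so large that $\bar w_T\leq\alpha/2$. Lemma \ref{lem:entropy} then gives $\varrho(\mu)\geq z\alpha/(2T)$.
\end{proof}

\subsection{The sharp bound for two-headed molecules}

In this subsection, $n=1$ and $K=\{1<|v|<b\}$ with $b>2$. We set $\alpha=1/(b+1)$. If $A\subset\R$ avoids $K$, then $|a-\tilde a|\leq1$ is an equivalence relation on $A$, because $b>2$. We call its classes \emph{layers}. Each layer has diameter at most $1$, and distinct layers are at distance at least $b$.

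\begin{proposition}\label{prop:sharp}
We have $\liminf_{z\to\infty}\inf_\mu\varrho(\mu)/z\geq\alpha$, where the infimum is over the translation-invariant Gibbs measures at activity $z$.
\end{proposition}

\begin{proof}
The set $[0,1]+(b+1)\Z$ avoids $K$ and has density $\alpha$. To apply Lemma \ref{lem:entropy}, we need a better bound on $Z_R(w_T)$.

Let $h>0$ with $1/h\in\N$. A box that contains no point of $h\Z^k$ has a side shorter than $h$. The particles of $\cP_R$ with such a box thus have $\lambda$-measure at most $khR^d$. Assign every other particle of $\cP_R$ to the lexicographically first point $y\in h\Z^k$ in its box, and let $\cS_y$ be the set of particles assigned to $y$. By \eqref{eq:submult},
\[
 Z_R(w_T)\leq e^{zkhR^d}\prod_{y\in h\Z^k\cap[0,R]^k}Z(\cS_y;w_T).
\]
The set $\cS_y$ is the product of $[0,R]$ with a set of boxes. Write $\int_{\cS_y}w_T\,\dd\lambda=c_yR$, and note that $\sum_yc_y\leq\bar w_TR^k$.

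All the boxes in $\cS_y$ overlap, so the transverse coordinates of an admissible subset of $\cS_y$ avoid $K$. Suppose that they form $\nu$ layers, with diameters summing to $D$. Then $D\leq\nu$ and $D+(\nu-1)b\leq R$. It follows that $D\leq\alpha(R+b)$ and $\nu\leq R/b+1$. Cut $[0,R]$ into $R/h$ intervals of length $h$. The occupied ones have total length at most
\[
 D+2h\nu\leq(\alpha+h)R+3 .
\]
Summing over the possible sets of occupied intervals, we get
\[
 Z(\cS_y;w_T)\leq2^{R/h}\exp\big(zc_y((\alpha+h)R+3)\big).
\]
There are at most $(R/h+1)^k$ points $y$, and $d=k+1$. Therefore
\[
 \limsup_{R\to\infty}R^{-d}\log Z_R(w_T)\leq z(\alpha+h)\bar w_T+zkh+h^{-k-1}\log2 .
\]
Insert this in Lemma \ref{lem:entropy}, divide by $zT$, and let $z\to\infty$ and then $h\to0$. The $\liminf$ in the statement is at least $\alpha(1-\bar w_T)/T$. As $T\to0$, this tends to $\alpha$, because $|B|$ has mean one.
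\end{proof}

\section{Freezing of the density}\label{sec:freezing}

Let $k\geq3$. We start by showing that the longitudinal averages inherit the hard core, up to an error of order $z$.

\begin{lemma}\label{lem:exclusion}
Let $\mu$ be a translation-invariant Gibbs measure, and let $I,J$ be bounded Borel sets with $J-I\subset K$. Then
\[
 \mu[M_IM_J]\leq Cz\sqrt{|I|\,|J|}.
\]
\end{lemma}

\begin{proof}
The sets $I$ and $J$ are disjoint, and a particle counted by $N_I(0)$ would conflict with any particle counted by $N_J(0)$. Hence $N_I(0)N_J(0)=0$ almost surely. Since $M_I$ and $M_J$ are the conditional expectations of $N_I(0)$ and $N_J(0)$ given the same $\sigma$-field,
\[
 0=\mu[N_I(0)N_J(0)]=\mu[M_IM_J]+\mu\big[(N_I(0)-M_I)(N_J(0)-M_J)\big].
\]
The claim follows from the Cauchy--Schwarz inequality and Corollary \ref{cor:average}.
\end{proof}

\subsection{General excluded set: No homogeneous pure phase}

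\begin{proof}[Proof of Theorem \ref{thm:freezing}]
By Corollary \ref{cor:average}, the limit in \eqref{eq:main} exists and equals
\[
 \Cov_\mu(M_I,M_J)=\mu[M_IM_J]-\varrho(\mu)^2|I|^2 .
\]
Lemma \ref{lem:exclusion} and Proposition \ref{prop:density} now give \eqref{eq:main}.

Since $K$ is open, we can fix a cube $I$ and a translate $J$ of it with $J-I\subset K$. For all sufficiently large $z$, the right-hand side of \eqref{eq:main} is negative. Let $\mu$ be any translation-invariant Gibbs measure at such an activity. By \eqref{eq:main}, it is not mixing.

As $\Cov_\mu(M_I,M_J)<0$, the variables $M_I$ and $M_J$ are not almost surely equal. They have the same mean, so the event $E=\{M_I>M_J\}$ has probability strictly between $0$ and $1$. It is a tail event. Thus $\mu$ is a non-trivial mixture of the distinct Gibbs measures $\mu[\,\cdot\mid E]$ and $\mu[\,\cdot\mid E^c]$, and it is not extremal. Finally, $E$ is invariant under $\Z^k$, and so
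\[
 \mu[N_I(0)\mid E]=\mu[M_I\mid E]>\mu[M_J\mid E]=\mu[N_J(0)\mid E].
\]
By Lemma \ref{lem:existence} there is at least one such $\mu$, which completes the proof.
\end{proof}

\begin{remark}[Three dimensions]
For $n=1$ and $k=2$, inequality \eqref{eq:infrared} and Proposition \ref{prop:density} still hold. The former shows that $\mu[(N_I(y)-N_I(0))^2]\leq Cz|I|\log(2+|y|)$ for $y\in\Z^2$. Let $I,J$ be as in Theorem \ref{thm:freezing}. By the hard core, $N_I(0)N_J(y)\leq-(N_I(y)-N_I(0))(N_J(y)-N_J(0))$. Hence
\[
 \Cov_\mu\big(N_I(0),N_J(y)\big)\leq Cz|I|\log(2+|y|)-cz^2|I|^2 .
\]
In $\R^3$, positional order thus persists up to distances exponential in $z$. We do not know how to reach infinite distances, since we have no white-noise bound in the transverse direction.
\end{remark}

\subsection{Two-headed molecules: Convergence to periodic layers}

\begin{proof}[Proof of Theorem \ref{thm:lamellar}]
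Denote by $\mu^z$ the chosen Gibbs measure at activity $z$. We first construct $m_z$. We claim that $M_I\leq z|I|$ almost surely. Otherwise, $E=\{M_I>z|I|\}$ would be a $\Z^k$-invariant tail event of positive probability. Lemma \ref{lem:poisson}, applied to the Gibbs measure $\mu^z[\,\cdot\mid E]$, would then give
\[
 \mu^z[M_I\mid E]=\mu^z[N_I(0)\mid E]\leq z|I|,
\]
which is absurd. On intervals with rational endpoints, $I\mapsto M_I$ is thus almost surely additive and bounded by $z|I|$. So there is a random function $0\leq m_z\leq1$ with $M_I=z\int_Im_z$ for these intervals and, by monotonicity, for all bounded intervals. The law of $m_z$ is translation invariant.

The set of measurable functions $\R\to[0,1]$ is compact and metrizable for the weak-$*$ topology. Let $m$ be a subsequential limit in law of $m_z$ as $z\to\infty$, and write $\mathbb E$ for its expectation. The law of $m$ is translation invariant. By Proposition \ref{prop:sharp} and Lemma \ref{lem:exclusion}, for bounded intervals $I$ and $J$,
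\begin{equation}\label{eq:limit}
 \mathbb E\Big[\int_Im\Big]\geq\frac{|I|}{b+1},\qquad\text{and}\qquad\mathbb E\Big[\int_Im\int_Jm\Big]=0\quad\text{if }J-I\subset K .
\end{equation}
Let $A$ be the closed support of the measure $m(a)\,\dd a$. Since $K$ is open, the second property in \eqref{eq:limit}, applied to open intervals with rational endpoints, shows that $A$ almost surely avoids $K$.

Set $\Phi(x)=\int_x^{x+b+1}m$. We claim that $\Phi\leq1$. The window $[x,x+b+1]$ meets at most two layers of $A$, since $2b>b+1$. If it meets at most one, the claim is clear. If it meets two, their parts in the window lie in $[x,u]$ and $[u+b,x+b+1]$ for some $u$, and these intervals have total length $1$. This proves the claim.

By the first property in \eqref{eq:limit}, $\mathbb E[\Phi(x)]\geq1$ for every $x$. As $\Phi$ is continuous, we get $\Phi\equiv1$ almost surely. Differentiating, we see that $m$ has period $b+1$.

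Let $u$ be the left endpoint of a layer. Then $u+b+1$ is the left endpoint of another layer. There is no third layer between the two, because it would have to be at distance at least $b$ from both. So all the mass of $m$ in $[u,u+b+1]$ lies in $[u,u+1]$. This mass equals $1$ and $m\leq1$, so $m$ is the indicator function of $u+[0,1]+(b+1)\Z$. By translation invariance, $u$ is uniform modulo $b+1$. All subsequential limits therefore have the law given in the theorem.
\end{proof}

\begin{thebibliography}{BLRW06}

\bibitem[AJJ10]{AJJ10} M. Aizenman, S. Jansen, and P. Jung. Symmetry breaking in quasi-1D Coulomb systems. \emph{Ann. Henri Poincar\'e}, 11:1453--1485, 2010.

\bibitem[AS89]{AS89} T. Arak and D. Surgailis. Markov fields with polygonal realizations. \emph{Probab. Theory Related Fields}, 80:543--579, 1989.

\bibitem[Aum15]{Aum15} S. Aumann. Spontaneous breaking of rotational symmetry with arbitrary defects and a rigidity estimate. \emph{J. Stat. Phys.}, 160:168--208, 2015.

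\bibitem[BK06]{BK06} M. Biskup and R. Koteck\'y. Forbidden gap argument for phase transitions proved by means of chessboard estimates. \emph{Comm. Math. Phys.}, 264:631--656, 2006.

\bibitem[BL15]{BL15} X. Blanc and M. Lewin. The crystallization conjecture: a review. \emph{EMS Surv. Math. Sci.}, 2:255--306, 2015.

\bibitem[BL23]{BL23} S. Betsch and G. Last. On the uniqueness of Gibbs distributions with a non-negative and subcritical pair potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 59:706--725, 2023.

\bibitem[BLRW06]{BLRW06} L. Bowen, R. Lyons, C. Radin, and P. Winkler. A solidification phenomenon in random packings. \emph{SIAM J. Math. Anal.}, 38:1075--1089, 2006.

\bibitem[Dav87]{Dav87} E. B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.}, 109:319--333, 1987.

\bibitem[DGJ20]{DGJ20} M. Disertori, A. Giuliani, and I. Jauslin. Plate-nematic phase in three dimensions. \emph{Comm. Math. Phys.}, 373:327--356, 2020.

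\bibitem[FP81]{FP81} J. Fr\"ohlich and C.-E. Pfister. On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems. \emph{Comm. Math. Phys.}, 81:277--298, 1981.

\bibitem[FSS76]{FSS76} J. Fr\"ohlich, B. Simon, and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.}, 50:79--95, 1976.

\bibitem[GK77]{GK77} N. Grewe and W. Klein. The Kirkwood--Salsburg equations for a bounded stable Kac potential. II. Instability and phase transitions. \emph{J. Math. Phys.}, 18:1735--1740, 1977.

\bibitem[GT22]{GT22} A. Giuliani and F. Theil. Long range order in atomistic models for solids. \emph{J. Eur. Math. Soc.}, 24:3505--3555, 2022.

\bibitem[KM41]{KM41} J. G. Kirkwood and E. Monroe. Statistical mechanics of fusion. \emph{J. Chem. Phys.}, 9:514--526, 1941.

\bibitem[KS25]{KS25} A. Korzhenkova and A. Sep\'ulveda. Vector-valued Gaussian free field conditioned to avoid a ball: Entropic repulsion of the norm and Freezing of spins. arXiv:2509.21538, 2025.

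\bibitem[Kun74]{Kun74} H. Kunz. The one-dimensional classical electron gas. \emph{Ann. Physics}, 85:303--335, 1974.

\bibitem[LMP99]{LMP99} J. L. Lebowitz, A. Mazel, and E. Presutti. Liquid--vapor phase transitions for systems with finite-range interactions. \emph{J. Stat. Phys.}, 94:955--1025, 1999.

\bibitem[LP18]{LP18} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem[LZ88]{LZ88} T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}, 157--158:249--271, 1988.

\bibitem[MR09]{MR09} F. Merkl and S. W. W. Rolles. Spontaneous breaking of continuous rotational symmetry in two dimensions. \emph{Electron. J. Probab.}, 14:1705--1726, 2009.

\bibitem[Pei26]{Pei26} Y. R. Pei. Macroscopic freezing of a vector Gaussian free field conditioned to avoid a ball. arXiv:2609.30330, 2026.

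\bibitem[Rad87]{Rad87} C. Radin. Low temperature and the origin of crystalline symmetry. \emph{Internat. J. Modern Phys. B}, 1:1157--1191, 1987.

\bibitem[Ric07]{Ric07} T. Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.}, 274:81--122, 2007.

\bibitem[Rue71]{Rue71} D. Ruelle. Existence of a phase transition in a continuous classical system. \emph{Phys. Rev. Lett.}, 27:1040--1041, 1971.

\bibitem[WR70]{WR70} B. Widom and J. S. Rowlinson. New model for the study of liquid--vapor phase transitions. \emph{J. Chem. Phys.}, 52:1670--1684, 1970.

\end{thebibliography}

\end{document}
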